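# Uniform Stability of Smooth Optimal Transport Maps and Exact Matching in Almost Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ and $Q$ have positive Hölder densities on smooth convex domains of $\mathbb R^d$, or on a cube. We prove that if both measures are perturbed by at most $\eta$ in the $\infty$-Wasserstein distance, then every optimal coupling of the perturbed measures lies within $O(\eta\log(1/\eta))$ of the graph of the original optimal transport map. The bound holds up to the boundary, allows both perturbed measures to be discrete, and is sharp. We use it to settle two questions. First, we find the uniform convergence rate of the one-sample empirical transport map, which is $(\log n/n)^{1/d}$ for $d\ge3$ and $\log n/\sqrt n$ for $d=2$. In the two-sample problem we find the rate up to logarithmic factors. Second, we show that the exact optimal matching between $n$ samples from $P$ and $n$ samples from $Q$ can be computed in expected time $n^{1+o(1)}$, without knowledge of either distribution.

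## 1. Introduction

An optimal matching between points $X_1,\dots,X_n$ and $Y_1,\dots,Y_n$ of $\mathbb R^d$ is a permutation

$$\hat\sigma\in\operatorname*{argmin}_{\sigma\in S_n}\sum_{i=1}^n\|X_i-Y_{\sigma(i)}\|^2. \tag{1}$$

For i.i.d. samples from $P$ and $Q$, the assignment $X_i\mapsto Y_{\hat\sigma(i)}$ is the empirical counterpart of the optimal transport map $T_0$ from $P$ to $Q$. Problem (1) and its semi-discrete version define multivariate ranks and quantiles (Chernozhukov et al., 2017; Hallin et al., 2021; Ghosal and Sen, 2022). It is also a basic problem of geometric optimization.

Its average error is well understood. Manole et al. (2024) showed that if $T_0$ is the gradient of a smooth and strongly convex potential, then the root mean square of the errors $\|Y_{\hat\sigma(i)}-T_0(X_i)\|$ is $n^{-1/d}$, up to logarithmic factors. Their idea is to place the curvature assumption on the population potential alone. It gives a quadratic penalty for departing from $T_0$, which applies to couplings of arbitrary measures, including discrete ones.

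We study two questions that an average bound leaves open.

- *How large is the worst error?* On the real line, this is answered by the Dvoretzky–Kiefer–Wolfowitz inequality. For $d\ge2$, the best general bound known to us interpolates from $L^2$, and has order $n^{-2/(d(d+2))}$ up to logarithmic factors.
- *How fast can (1) be solved exactly?* On the real line, sorting suffices. For $d\ge2$, multiscale solvers are observed to scale almost linearly on smooth instances, but the proved running times are $n^{3/2}$ or worse.

The two questions are linked. If every error is of order $n^{-1/d}$ up to logarithms, then each point has only polylogarithmically many possible partners, and a coarser matching can locate them.

**Our Contributions.** We work under conditions (S1) and (D1) of Section 2.

(i) In Section 3.1, we prove a stability bound in the uniform norm. If $\hat P$ and $\hat Q$ are within $W_\infty$-distance $\eta$ of $P$ and $Q$, every pair in the support of an optimal coupling is within $C\eta\log(1/\eta)$ of the graph of $T_0$. The logarithm is necessary. The proof localizes the curvature inequality of Manole et al. (2024) to small balls.

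(ii) In Section 3.2, we show that the optimal map $T_n$ from $P$ to the empirical measure of $Q$ satisfies, with probability tending to one,

$$\|T_n-T_0\|_{L^\infty(P)}\asymp\rho_n:=\begin{cases}\log n/\sqrt n,&d=2,\\ (\log n/n)^{1/d},&d\ge3.\end{cases}$$

In Section 3.3, we show that the worst error of the matching (1) is $n^{-1/d}$ up to logarithmic factors.

(iii) In Section 4, we give a deterministic algorithm for discrete optimal transport which is exact on every input. Its expected running time on samples from $P$ and $Q$ is $n^{1+o(1)}$. The exponent is optimal, since the input must be read.

**Related Work.** Uniform consistency of empirical transport maps, without a rate, was proved by Chernozhukov et al. (2017) and Hallin et al. (2021). Rates in $L^2$ are due to Ghosal and Sen (2022), Manole et al. (2024) and Balakrishnan and Manole (2025), among others. Monotonicity turns an $L^2$ error $\varepsilon$ into a uniform error $\varepsilon^{2/(d+2)}$ (Bouchitté et al., 2007; Ambrosio et al., 2019). This gives the rate quoted above.

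The closest earlier work is the large-scale regularity theory of Goldman, Huesmann and Otto (2021) and Goldman and Huesmann (2022), which builds on Goldman and Otto (2020). It gives sharp local bounds on the displacement between a uniform sample and Lebesgue measure on the torus. In that case, the polynomial order of $\rho_n$ can be extracted from their results. Goldman, Huesmann and Otto (2023) point out that this theory requires one marginal to be constant, which leaves out the two-sample problem. We share their strategy of comparison with a linear elliptic equation. Our proof is different, and covers two rough marginals, distinct non-constant densities, and boundaries.

On the algorithmic side, minimum cost flow solves (1) in time $n^{2+o(1)}$ (Chen et al., 2022). For planar points with polynomially bounded integer coordinates, Sharathkumar and Agarwal (2012) obtain $O(n^{3/2+\epsilon})$. For two planar samples from one common distribution, and the unsquared cost, Gattani et al. (2023) obtain expected time about $n^{7/4}$. These results need no smoothness. Multiscale methods were developed by Mérigot (2011), Oberman and Ruan (2015), Schmitzer (2016) and Gerber and Maggioni (2017). Our algorithm follows their design and uses Schmitzer's optimality certificate. What is new is the proof that the sparse graphs contain the optimum and have almost linear size.

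**Recent Work.** Recent papers on quadratic matching study the fluctuations of its cost (Feng and Mordant, 2026), its mean for distinct planar distributions (Xu, 2026), and its concentration (D'Achille et al., 2026). The last of these bounds individual edges by a local energy, using monotonicity. Without a curvature assumption, Brenier maps are in general only $1/3$-Hölder stable in $W_2$, even for the $L^2$ norm (OpenAI, 2026). To our knowledge, the results in (i)–(iii) are new.

**Notation.** The constants $C,c>0$ depend only on $d,P,Q$ unless stated otherwise, and may change from line to line. We write $B(x,r)$ for the closed Euclidean ball, $U(x,r)=\Omega\cap B(x,r)$, and $\partial\varphi$ for the subdifferential of a convex function. The distance $W_\infty(\mu,\nu)$ is the least $\eta$ for which $\mu$ and $\nu$ have a coupling supported in $\{\|x-y\|\le\eta\}$. Optimality always refers to the squared Euclidean cost.

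## 2. Background on Optimal Transport

We assume the following throughout.

**(S1)** $d\ge2$, and $\Omega,\Omega'\subseteq[0,1]^d$ are compact convex sets with nonempty interior. Either both have $C^{1,1}$ boundary, or both equal $[0,1]^d$.

**(D1)** $P$ and $Q$ have strictly positive, Hölder continuous densities $p$ on $\Omega$ and $q$ on $\Omega'$.

Convexity gives $P(U(x,r))\asymp r^d$ for $x\in\Omega$ and bounded $r$. Let $T_0=\nabla\varphi_0$ be the Brenier map from $P$ to $Q$, and write $H=\nabla^2\varphi_0$.

**Proposition 1 (Regularity).** *There exist $\alpha\in(0,1)$ and $\lambda\ge1$ such that $p\in C^\alpha(\Omega)$, $\varphi_0\in C^{2,\alpha}(\Omega)$, $T_0$ is a bijection from $\Omega$ to $\Omega'$, and $\lambda^{-1}I\preceq H\preceq\lambda I$ on $\Omega$.*

For $C^{1,1}$ domains, this is Theorem 1.1 of Chen, Liu and Wang (2021), applied to $\det H=p/(q\circ T_0)$. The right-hand side is Hölder continuous by Caffarelli (1992), and the lower bound on $H$ follows from the equation. The cube is treated by reflection in Appendix A. It follows that $T_0$ is $\lambda$-bi-Lipschitz, and that

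$$\langle T_0(z)-T_0(x),z-x\rangle\ge\lambda^{-1}\|T_0(z)-T_0(x)\|^2,\qquad x,z\in\Omega. \tag{2}$$

We use two further published results. Let $P_n$ and $Q_n$ be the empirical measures of independent i.i.d. samples of size $n\ge2$ from $P$ and $Q$.

**Theorem 2 (García Trillos and Slepčev, 2015).** *With probability at least $1-Cn^{-2}$, both $W_\infty(P_n,P)$ and $W_\infty(Q_n,Q)$ are at most $C\kappa_n$. Here $\kappa_n=(\log n)^{3/4}/\sqrt n$ if $d=2$, and $\kappa_n=(\log n/n)^{1/d}$ if $d\ge3$.*

**Theorem 3 (van den Brand et al., 2023).** *Consider a directed graph with at most $m$ edges, and integer costs, capacities and demands bounded by $m^{O(1)}$. A deterministic algorithm finds an integral minimum cost flow, or reports infeasibility, in time $m^{1+o(1)}$.*

## 3. Uniform Error Bounds

### 3.1 A Uniform Stability Bound

**Theorem 4.** *Let $\eta>0$, and let $\hat P,\hat Q$ be any probability measures on $\mathbb R^d$ with $W_\infty(\hat P,P)\le\eta$ and $W_\infty(\hat Q,Q)\le\eta$. Let $\hat\pi$ be an optimal coupling of $\hat P$ and $\hat Q$. For every $(\hat x,\hat y)\in\operatorname{supp}\hat\pi$ and every $x\in U(\hat x,\eta)$,*

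$$\|\hat y-T_0(x)\|\le C\eta\log(2+1/\eta).$$

The proof is given in Appendix B. Several comments are in order.

- The measures $\hat P,\hat Q$ may be discrete, and need not be supported in $\Omega,\Omega'$. The coupling need not be unique.
- Discretizing both marginals on a mesh of width $h$ moves the optimal coupling by $O(h\log(1/h))$ in the maximum norm.
- Let $w$ be the difference between the perturbed and population potentials. Curvature of $\varphi_0$ shows that $w$ increases quadratically along each displaced pair. Averaging this inequality over the whole domain gives an $L^2$ bound, as in Manole et al. (2024). We average it against a cutoff, on balls whose radius is a large multiple of the unknown worst error. This bounds the local mean square error by the local oscillation of $w$. The oscillation is then controlled by the linearized marginal constraint.

**Proposition 5 (Sharpness).** *Let $P=Q$ be uniform on $\Omega$. For every small enough $\eta$, there exists $\hat Q$ with $W_\infty(\hat Q,Q)\le\eta$ such that the optimal map $\hat T$ from $P$ to $\hat Q$ satisfies $\|\hat T-T_0\|_{L^\infty(P)}\ge c\eta\log(1/\eta)$.*

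### 3.2 Upper and Lower Bounds for One-Sample Empirical Maps

Let $T_n$ be the optimal map from $P$ to $Q_n$. When $P$ is a reference distribution, $T_n$ is the empirical quantile map of the sample. Randomness gives cancellations which improve on Theorem 4.

**Theorem 6 (Uniform Rate).** *With probability at least $1-Cn^{-2}$, we have $\|T_n-T_0\|_{L^\infty(P)}\le C\rho_n$. With probability tending to one, we have $\|T_n-T_0\|_{L^\infty(P)}\ge c\rho_n$.*

By Theorem 2, some coupling of $P$ and $Q_n$ stays within $C\kappa_n$ of the graph of $T_0$. The optimal map achieves this order when $d\ge3$. In the plane, it is worse by a factor of order $(\log n)^{1/4}$.

### 3.3 Bounds for Two-Sample Empirical Maps

**Corollary 7.** *With probability tending to one, the matching (1) satisfies*

$$c\,(\log n/n)^{1/d}\le\max_{1\le i\le n}\|Y_{\hat\sigma(i)}-T_0(X_i)\|\le C\kappa_n\log n.$$

*The upper bound fails with probability at most $Cn^{-2}$.*

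The upper bound also holds when one sample is replaced by a deterministic reference grid within $W_\infty$-distance $C\kappa_n$ of its distribution. This is the usual construction of multivariate ranks. Theorem 6 and Corollary 7 are proved in Appendix C.

## 4. Exact Computation in Almost Linear Time

Fix an integer $A\ge1$. An *input* is a pair of probability measures $\hat P,\hat Q$ on $[0,1]^d$, each given as a list of at most $n$ atoms. All coordinates and weights are integer multiples of $n^{-A}$, and the weights are positive. For large $n$, set

$$J=\lfloor\log_2(n^{1/d}/\log n)\rfloor,\qquad h=2^{-J},\qquad\Lambda=\lceil\log n\rceil^2.$$

We call the input *regular* if $W_\infty(\hat P,P)\le h$, $W_\infty(\hat Q,Q)\le h$, and each dyadic cube of side $h$ contains at most $(\log n)^{d+1}$ atoms of either measure.

For $0\le j\le J$, obtain the *level $j$* measures by moving each atom to the lower corner of its half-open dyadic cube of side $2^{-j}$, and merging coincident atoms. Level $J+1$ is the input itself. Each atom at level $j+1$ has a parent at level $j$. The algorithm is as follows.

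1. **Initialization.** Find an optimal coupling $\pi_0$ at level $0$, where each measure has at most $2^d$ atoms.
2. **Refinement.** For $j=0,\dots,J$, choose for each source atom $x$ at level $j$ a partner $t_j(x)$ with $\pi_j(x,t_j(x))>0$. Join each child of $x$ to all target atoms at level $j+1$ within distance $\Lambda2^{-j}$ of $t_j(x)$. Let $\pi_{j+1}$ be optimal among couplings supported on these edges.
3. **Shielding.** Put $\pi=\pi_{J+1}$, and choose partners $t(x)$ under $\pi$. Let $\mathcal N(x)$ be the set of source atoms within distance $\Lambda h$ of $x$. Call a cube *shielded from $x$* if some $x'\in\mathcal N(x)$ satisfies $\langle x'-x,y-t(x')\rangle>0$ for all $y$ in its closure. For each $x$, descend the tree of dyadic cubes containing target atoms down to side $h$, discarding shielded cubes.
4. **Certification.** Let $\mathcal G$ consist of the support of $\pi$, the edges $(x,t(x'))$ with $x'\in\mathcal N(x)$, and the edges from each $x$ to the target atoms in its surviving cubes of side $h$. Return $\pi$ if it is optimal among couplings supported on $\mathcal G$.

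Each restricted problem is solved by Theorem 3. We interleave these steps with a solver for the complete bipartite graph, and return the first answer. If a restricted problem is infeasible or certification fails, only the dense solver continues.

**Theorem 8 (Exact Algorithm).** *On every input, the algorithm returns an optimal coupling in time $n^{2+o(1)}$. On regular inputs, it runs in time $n^{1+o(1)}$.*

The algorithm uses no information about $P$, $Q$, their supports, or the constant in Theorem 4.

**Corollary 9 (Random Matching).** *Round the coordinates of the samples $X_i\sim P$ and $Y_i\sim Q$ down to multiples of $n^{-7}$. The algorithm finds an optimal matching of the rounded samples in expected time $n^{1+o(1)}$. With probability at least $1-Cn^{-2}$, this is also the unique optimal matching of the unrounded samples.*

Both results are proved in Appendix D. The sharp exponent in Theorem 4 is essential here. The same scheme with the interpolated rate $n^{-2/(d(d+2))}$ would need about $n^{2-2/(d+2)}$ edges.

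## 5. Discussion

Curvature of the population potential, used locally, controls every pair of an optimal coupling. This determines the uniform rate of empirical transport maps, and shows that smooth matching problems can be solved exactly in almost linear time.

Our results have limitations. Corollary 7 leaves a logarithmic gap. Our assumptions exclude nonconvex supports, and also the spherical uniform reference of Hallin et al. (2021), whose density is unbounded. The dimension is fixed, and the logarithmic factors in Theorem 8 have exponents that grow with $d$. Finally, the flow algorithm of Theorem 3 is not yet practical, although the reduction to sparse graphs works with any flow solver.

## Appendix A. Elliptic Estimates

### A.1 Proof of Proposition 1 for the Cube

Extend $p$ and $q$ by even reflection to $2\mathbb Z^d$-periodic Hölder functions. By Cordero-Erausquin (1999), as restated in Section 2.2 of Manole et al. (2024), the periodic transport problem has a strongly convex potential $\varphi_0\in C^{2,\alpha}$, with $\varphi_0-\|\cdot\|^2/2$ periodic.

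By uniqueness, this periodic function is even about every hyperplane $\{x_i=k\}$, $k\in\mathbb Z$. Thus $\partial_i\varphi_0=k$ on that hyperplane. Since $\partial_i\varphi_0$ increases with $x_i$, the map $\nabla\varphi_0$ preserves each lattice cube. Its restriction to $[0,1]^d$ is therefore the Brenier map from $P$ to $Q$. It is onto because $Q$ has full support. ∎

### A.2 The Linearized Equation

Define $\mathcal E(u,\zeta)=\int\langle H^{-1}\nabla u,\nabla\zeta\rangle\,dP$. We use the classical Schauder estimate for the conormal problem.

**Lemma 10.** *Let $x\in\Omega$, $0<R\le\sqrt d$, and $g\in L^\infty(\Omega)$. Suppose $u\in H^1(\Omega)$ satisfies $\mathcal E(u,\zeta)=\int g\zeta\,dP$ for all $\zeta\in H^1(\Omega)$ vanishing outside $B(x,2R)$. Then*

$$\|\nabla u\|_{L^\infty(U(x,R))}+R^\alpha[\nabla u]_{C^\alpha(U(x,R))}\le CR^{-d/2}\|\nabla u\|_{L^2(U(x,2R))}+CR\|g\|_{L^\infty(U(x,2R))}.$$

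For $C^{1,1}$ domains, see Lieberman (2013, Chapter 5). For the cube, Appendix A.1 shows that $pH^{-1}$ extends by reflection to a $C^\alpha$ matrix field. The even extension of $u$ solves the extended equation, so the interior estimate applies (Gilbarg and Trudinger, 2001, Theorem 8.32).

**Lemma 11.** *Let $x_1\in\Omega$ and $0<r\le1$, and put $R_x=r+\|x-x_1\|$. Suppose $g$ vanishes outside $U(x_1,6r)$, $|g|\le r^{-d}$, and $\int g\,dP=0$. There is a function $f$ with $\mathcal E(f,\zeta)=\int g\zeta\,dP$ for all $\zeta\in H^1(\Omega)$, such that for $x,z\in\Omega$ with $\|x-z\|\le r$,*

$$|f(x)|\le CrR_x^{1-d},\qquad\|\nabla f(x)\|\le CrR_x^{-d},\qquad\|\nabla f(x)-\nabla f(z)\|\le CrR_x^{-d-\alpha}\|x-z\|^\alpha.$$

*Proof.* The Lax–Milgram theorem gives $f$, up to a constant. Testing with $f$, and using the Poincaré inequality on $U(x_1,6r)$, gives $\|\nabla f\|_{L^2}\le Cr^{1-d/2}$. Lemma 10 with radius $r$ then proves both gradient bounds when $\|x-x_1\|\le24r$.

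Let $12r\le R\le\sqrt d$, and let $F$ be an $L^2$ vector field vanishing on $B(x_1,R)$. Solve $\mathcal E(u,\zeta)=\int\langle F,\nabla\zeta\rangle\,dx$ for all $\zeta$. Then $\|\nabla u\|_{L^2}\le C\|F\|_{L^2}$, so Lemma 10 gives $\|\nabla u\|\le CR^{-d/2}\|F\|_{L^2}$ on $U(x_1,R/2)$. Since $g$ has mean zero,

$$\int\langle F,\nabla f\rangle\,dx=\int gu\,dP\le CrR^{-d/2}\|F\|_{L^2}.$$

Hence $\|\nabla f\|_{L^2(\Omega\setminus B(x_1,R))}\le CrR^{-d/2}$. For $\|x-x_1\|>24r$, the gradient bounds now follow from Lemma 10 at $x$ with radius $\|x-x_1\|/4$.

Choose a ball $B_*\subset\Omega$ of radius $c$, at distance at least $c$ from $x_1$. Normalize $f$ to vanish at its center, so that $|f|\le Cr$ on $B_*$. For $x\ne x_1$, choose $z\in B_*$ such that $z-x$ and $x_1-x$ form an angle bounded below by a constant. The point of the segment $[x,z]$ at distance $t$ from $x$ is at distance at least $c(\|x-x_1\|+t)$ from $x_1$. Therefore

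$$|f(x)|\le Cr+Cr\int_0^\infty(R_x+t)^{-d}\,dt\le CrR_x^{1-d}.$$

The case $x=x_1$ follows by continuity. ∎

## Appendix B. Proofs of Stability Bounds

### B.1 Preliminary Estimates

The left-hand side in Theorem 4 is at most $\operatorname{diam}\Omega'+\eta$. We may therefore assume that $\eta\le1$ is smaller than any given constant.

Since $\hat\pi$ is optimal, its support lies in the graph of $\partial\varphi$ for a convex function $\varphi$. Replace $\varphi$ by the supremum of its supporting affine functions indexed by $\operatorname{supp}\hat\pi$. Then $\varphi$ is finite on $\mathbb R^d$, and all its subgradients lie in the convex set $\Omega'+B(0,\eta)$. Define $w=\varphi-\varphi_0$ on $\Omega$, and

$$L=\eta+\sup\{\|\hat y-T_0(x)\|:\ x\in\Omega,\ \|\hat x-x\|\le\eta,\ \hat y\in\partial\varphi(\hat x)\}.$$

Note that $L\le C$. We shall prove that $L\le C\eta\log(2/\eta)$.

Gluing couplings gives a random vector $(X,\hat X,\hat Y,Y)$ with

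$$X\sim P,\qquad(\hat X,\hat Y)\sim\hat\pi,\qquad Y\sim Q,\qquad\|X-\hat X\|\le\eta,\qquad\|Y-\hat Y\|\le\eta.$$

When $\hat P=P$, we take $\hat X=X$. We write $\mathsf E$ for expectation over this vector. Put $Z=T_0^{-1}(Y)$, and $e(x)=\eta+\operatorname{diam}\partial\varphi(B(x,\eta))$. Then $Z\sim P$, and almost surely

$$\|Z-X\|\le\lambda L,\qquad\|\nabla\varphi(X)-T_0(Z)\|\le e(X)\le2L. \tag{3}$$

The first lemma is a version of the monotonicity argument of Bouchitté et al. (2007) and Goldman and Otto (2020).

**Lemma 12.** *For all $x\in\Omega$, $\hat x\in\mathbb R^d$ and $\hat y\in\partial\varphi(\hat x)$,*

$$\|\hat y-T_0(x)\|\le C(\|\hat x-x\|+L). \tag{4}$$

*Moreover, either $L\le C\eta$, or there exists $x_1\in\Omega$ such that*

$$L^{d+2}\le C\,\mathsf E\big[\|Z-X\|^2;\,X\in B(x_1,L)\big]. \tag{5}$$

*Proof.* Let $M=\|\hat y-T_0(x)\|$. Suppose that $\|\hat x-x\|+\eta\le c_0M$, where $c_0\le1/2$ is a small constant. Choose $y_0\in\Omega'$ within $\eta$ of $\hat y$. Put $v=(y_0-T_0(x))/2$ and $x_1=T_0^{-1}(T_0(x)+v)$, which is defined because $\Omega'$ is convex. Then $M/4\le\|v\|\le M$ and $\|x_1-x\|\le\lambda M$. By (2), $\langle v,x_1-x\rangle\ge M^2/(16\lambda)$.

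If $\|X-x_1\|\le c_0M$ and $\|Z-X\|\le c_0M$, then

$$\|\hat y-\hat Y-v\|\le4\lambda c_0M,\qquad\|\hat X-\hat x-(x_1-x)\|\le2c_0M.$$

For small $c_0$, these bounds give $\langle\hat y-\hat Y,\hat X-\hat x\rangle>0$. This contradicts the monotonicity of $\partial\varphi$. Hence $\|Z-X\|>c_0M$ almost surely on the event $\{X\in B(x_1,c_0M)\}$, which has probability at least $cM^d$.

By (3), this forces $M\le\lambda L/c_0$, and (4) follows. If $L\ge4\eta/c_0$, apply the same conclusion to a triple in the definition of $L$ with $L/2\le M\le L$. This gives (5). ∎

The next lemma says that the subdifferential has small oscillation on average. A global estimate of this kind appears in Carlier et al. (2025).

**Lemma 13.** *For $x_0\in\Omega$ and $R\ge L$, we have $\mathsf E[e(X);X\in B(x_0,R)]\le C\eta R^d$.*

*Proof.* For a function $u$, let $\mathcal Au(x)$ be its Lebesgue average over $B(x,3\eta)$. Fix $x$, and let $u\ge0$ be $\varphi$ minus a supporting affine function at $x$. Subgradients of $u$ on $B(x,\eta)$ have norm at most $\eta^{-1}\sup_{B(x,2\eta)}u$. By Jensen's inequality on balls of radius $\eta$, this supremum is at most $3^d\mathcal Au(x)$. Thus

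$$e(x)\le\eta+C\eta^{-1}(\mathcal A\varphi-\varphi)(x),\qquad\mathcal A\varphi-\varphi\ge0.$$

Let $\zeta\ge0$ be smooth, equal to one on $B(x_0,R)$, supported in $B(x_0,2R)$, and such that $\|\nabla^2\zeta\|\le CR^{-2}$. Let $\ell(x)=\varphi(x_0)+\langle T_0(x_0),x-x_0\rangle$. By (4), $|\varphi-\ell|\le CR^2$ on $B(x_0,5R)$. The operator $\mathcal A$ is symmetric and fixes affine functions, so

$$\int\zeta\,(\mathcal A\varphi-\varphi)\,dx=\int(\varphi-\ell)(\mathcal A\zeta-\zeta)\,dx\le CR^d\cdot R^2\cdot\eta^2R^{-2}.$$

The claim follows since $p$ is bounded. ∎

We now use the curvature of the population potential. Convexity of $\varphi$ and strong convexity of $\varphi_0$ give

$$\varphi(Z)-\varphi(X)\ge\langle\nabla\varphi(X),Z-X\rangle,\qquad\varphi_0(X)-\varphi_0(Z)\ge\langle T_0(Z),X-Z\rangle+\tfrac1{2\lambda}\|Z-X\|^2.$$

Adding these and using (3), we obtain

$$w(Z)-w(X)\ge\tfrac1{2\lambda}\|Z-X\|^2-\lambda L\,e(X). \tag{6}$$

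This is a pointwise form of the mechanism behind the stability bounds of Manole et al. (2024). The left-hand side has mean zero, because $X$ and $Z$ have the same law. Lemma 13 thus gives $\mathsf E\|Z-X\|^2\le C\eta L$. By Lemma 12,

$$L\le C\eta^{1/(d+1)}. \tag{7}$$

### B.2 A Localized Stability Bound

Let $K\ge\lambda$ and $\delta\in(0,1)$ be constants, to be chosen. Let $r$ be the integer power of two in $[KL,2KL)$. By (7), $r\le1$ once $\eta$ is small in terms of $K$. In this subsection and the next, no constant depends on $K$. Define

$$N^2=\sup_{x_0\in\Omega}r^{-d}\,\mathsf E\big[\|Z-X\|^2;\,X\in B(x_0,r)\big].$$

Covering larger balls by balls of radius $r$ shows that, for $x_0\in\Omega$ and $R\ge r$,

$$\mathsf E\big[\|Z-X\|^2;X\in B(x_0,R)\big]\le CR^dN^2,\qquad\int_{U(x_0,R)}\|\nabla w\|^2dP\le CR^d(N^2+\eta L). \tag{8}$$

The second bound uses $\|\nabla w(X)\|\le\lambda\|Z-X\|+e(X)$, together with (3) and Lemma 13.

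For each dyadic $r$, fix in advance a maximal $\delta r$-separated subset $\mathcal X_r$ of $\Omega$. Let $\bar w(x)$ be the $P$-average of $w$ over $U(x,\delta r)$, and define

$$V=r^{-1}\max\{|\bar w(x_1)-\bar w(x_2)|:\ x_1,x_2\in\mathcal X_r,\ \|x_1-x_2\|\le5r\}.$$

**Lemma 14.** *There is a choice of $\delta$, independent of $K$, for which $N\le C(V+\sqrt{\eta L})$.*

*Proof.* Constants in this proof do not depend on $\delta$. Fix $x_0\in\Omega$, choose $x_1\in\mathcal X_r$ within $\delta r$ of $x_0$, and put $\tilde w=w-\bar w(x_1)$. The convex sets $U(x_2,\delta r)$, for $x_2\in\mathcal X_r\cap B(x_0,4r)$, cover $U(x_0,3r)$ with bounded overlap. The Poincaré inequality on each of them, and (8), give

$$\int_{U(x_0,3r)}\tilde w^2\,dP\le Cr^{d+2}\big(\delta^2(N^2+\eta L)+V^2\big). \tag{9}$$

Let $\chi:\mathbb R^d\to[0,1]$ be $r^{-1}$-Lipschitz, equal to one on $B(x_0,r)$, and zero outside $B(x_0,2r)$. Since $X$ and $Z$ have the same law,

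$$\mathsf E[\chi(X)(w(Z)-w(X))]=\mathsf E[(\chi(X)-\chi(Z))\,\tilde w(Z)].$$

The integrand on the right vanishes unless $X,Z\in B(x_0,3r)$, because $\|Z-X\|\le r$. By the Cauchy–Schwarz inequality, (8) and (9), its expectation is at most $Cr^dN\big(\delta(N+\sqrt{\eta L})+V\big)$.

Multiply (6) by $\chi(X)$, take expectations, and apply Lemma 13. Taking the supremum over $x_0$ yields

$$N^2\le C\eta L+CN\big(\delta(N+\sqrt{\eta L})+V\big).$$

Choose $\delta$ so that $C\delta\le1/2$. The claim follows from Young's inequality. ∎

### B.3 Linearization of the Marginal Constraint

Keep this value of $\delta$. For each pair $x_1,x_2$ in the definition of $V$, put

$$g=\frac{\mathbf 1_{U(x_1,\delta r)}}{P(U(x_1,\delta r))}-\frac{\mathbf 1_{U(x_2,\delta r)}}{P(U(x_2,\delta r))}.$$

A constant multiple of $g$ satisfies the hypotheses of Lemma 11. Let $f$ be the solution corresponding to $g$, and let $\mathcal F_r$ be the set of these solutions. This set has at most $Cr^{-d}$ elements, and does not depend on $\hat P$ or $\hat Q$.

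**Lemma 15.** *We have $V\le CK^{-\alpha}N+C\eta\log(2/r)$. If $\hat P=P$ and $\hat Q$ is supported in $\Omega'$, then also*

$$V\le CK^{-\alpha}(N+\eta)+\Xi_r,\qquad\text{where }\ \Xi_r=r^{-1}\max_{f\in\mathcal F_r}\Big|\int f\circ T_0^{-1}\,d(\hat Q-Q)\Big|.$$

*Proof.* Since $w$ is Lipschitz, it is an admissible test function. Therefore

$$\bar w(x_1)-\bar w(x_2)=\mathsf E\langle\nabla f(X),H(X)^{-1}\nabla w(X)\rangle.$$

Let $Z'$ be any $\Omega$-valued random variable with $\|Z'-X\|\le\lambda L$. Proposition 1 and Lemma 11 give

$$H(X)^{-1}\nabla w(X)=Z'-X+O\big(\|\nabla\varphi(X)-T_0(Z')\|+L^\alpha\|Z'-X\|\big),$$

$$f(Z')-f(X)=\langle\nabla f(X),Z'-X\rangle+O\big(rR_X^{-d-\alpha}L^\alpha\|Z'-X\|\big).$$

As $R_X$ is bounded, $R_X^{-d}\le CR_X^{-d-\alpha}$. It follows that

$$\begin{aligned}&r^{-1}\big|\bar w(x_1)-\bar w(x_2)-\mathsf E[f(Z')-f(X)]\big|\\&\qquad\le C\,\mathsf E\big[R_X^{-d}\|\nabla\varphi(X)-T_0(Z')\|\big]+CL^\alpha\,\mathsf E\big[R_X^{-d-\alpha}\|Z'-X\|\big].\end{aligned} \tag{10}$$

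Suppose $\Theta\ge0$ satisfies $\mathsf E[\Theta;X\in B(x_1,R)]\le aR^d$ for all $R\ge r$. Summing over dyadic annuli gives

$$\mathsf E[R_X^{-d}\Theta]\le Ca\log(2/r),\qquad\mathsf E[R_X^{-d-\alpha}\Theta]\le Car^{-\alpha}.$$

By Lemma 13, this applies to $\Theta=e(X)$ with $a=C\eta$. By (8) and the Cauchy–Schwarz inequality, it applies to $\Theta=\|Z-X\|$ with $a=CN$.

Take $Z'=Z$ in (10). Then $\mathsf E[f(Z)-f(X)]=0$, and the first claim follows from (3) and $L/r\le1/K$.

For the second claim, $\hat Y=\nabla\varphi(X)$ almost surely. Take $Z'=T_0^{-1}(\hat Y)$. The first term on the right of (10) vanishes, and $\|Z'-X\|\le\|Z-X\|+\lambda\eta$. Finally, $\mathsf E[f(Z')-f(X)]=\int f\circ T_0^{-1}d(\hat Q-Q)$. ∎

### B.4 Proof of Theorem 4

Combine Lemmas 14 and 15, and fix $K$ so large that the resulting coefficient of $N$ is at most $1/2$. Since $r\ge\eta$,

$$N\le C\eta\log(2/\eta)+C\sqrt{\eta L}.$$

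By Lemma 12, either $L\le C\eta$, or $L^{d+2}\le Cr^dN^2\le C(2KL)^dN^2$. In both cases, $L\le C(\eta+N)$. Young's inequality now gives $L\le C\eta\log(2/\eta)$. ∎

The same argument, using the second part of Lemma 15, shows that for small $\eta$,

$$L\le C\eta+C\max_{r\in[\eta,1]\text{ dyadic}}\Xi_r,\qquad\text{if }\hat P=P\text{ and }\operatorname{supp}\hat Q\subseteq\Omega'. \tag{11}$$

### B.5 Proof of Proposition 5

Translate so that the origin is interior to $\Omega$. Let $\zeta$ be a smooth cutoff, supported in the interior of $\Omega$ and equal to one near the origin. In this proof, $x_1,x_2$ denote coordinates. Put

$$\theta=-\tfrac12\zeta\log(\|x\|^2+\eta),\qquad u=\eta x_1\theta,\qquad b=\eta\big(\partial_2(x_2\theta),-\partial_1(x_2\theta),0,\dots,0\big).$$

For $k=1,2$, we have $\|\nabla^k\theta\|\le C(\sqrt\eta+\|x\|)^{-k}$. Hence $\nabla u$ and $b$ both equal $(\eta\theta,0,\dots,0)+O(\eta)$, and both have derivatives of size $O(\sqrt\eta)$.

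For small $\eta$, the map $\hat T=\mathrm{Id}+\nabla u$ is the gradient of a convex function. It is therefore optimal from $P$ to $\hat Q=\hat T_\#P$. It is continuous and moves the origin by $\frac12\eta\log(1/\eta)$.

The field $b$ is divergence-free, so its time-one flow $\Phi$ preserves $P$. Moreover, $\|\Phi-\mathrm{Id}-b\|_\infty\le\|\nabla b\|_\infty\|b\|_\infty=o(\eta)$. Thus $W_\infty(\hat Q,P)\le\|\hat T-\Phi\|_\infty\le C\eta$. Replacing $\eta$ by $\eta/C$ proves the claim. ∎

## Appendix C. Proofs of Bounds for Empirical Maps

### C.1 Upper Bounds

By Theorem 2, we may take $\eta=C\kappa_n$, with $C\ge1$, outside an event of probability $Cn^{-2}$. Theorem 4 then gives the upper bound in Corollary 7.

For Theorem 6, we apply (11) with $\hat Q=Q_n$, noting that $\|T_n-T_0\|_{L^\infty(P)}\le L$. By Lemma 11, each $f\in\mathcal F_r$ satisfies

$$\|f/r\|_\infty\le Cr^{1-d},\qquad\int(f/r)^2dP\le Cv(r),\qquad v(r)=\begin{cases}\log(2/r),&d=2,\\ r^{2-d},&d\ge3.\end{cases}$$

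The points $T_0^{-1}(Y_i)$ are i.i.d. with law $P$. The deterministic sets $\mathcal F_r$, for dyadic $r\in[\kappa_n,1]$, contain at most $Cn$ functions in total. By Bernstein's inequality and a union bound, with probability at least $1-Cn^{-2}$,

$$\Xi_r\le C\sqrt{\frac{v(r)\log n}{n}}+C\,\frac{r^{1-d}\log n}{n}\le C\rho_n$$

for all these $r$. Since $\kappa_n\le C\rho_n$, the claim follows. ∎

### C.2 Lower Bounds from Empty Balls

Place at least $cn/\log n$ disjoint balls in $\Omega'$, each of radius $s=c(\log n/n)^{1/d}$ and $Q$-mass at most $\log n/(2n)$. Each contains no $Y_j$ with probability at least $n^{-1/2-o(1)}$, and these events are pairwise negatively correlated. By Chebyshev's inequality, some ball $B(y,s)$ is empty with probability tending to one.

On $T_0^{-1}(B(y,s/2))$, we then have $\|T_n-T_0\|\ge s/2$. This proves the lower bound of Theorem 6 for $d\ge3$. The same set has $P$-mass at least $c\log n/n$. By independence of the samples, it contains some $X_i$ with probability tending to one. This proves the lower bound of Corollary 7. ∎

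### C.3 The Lower Bound of Theorem 6 in the Plane

Set $a=n^{-1/10}$ and $b=n^{-1/20}$. Choose at least $cn^{1/10}$ disjoint balls $B_k=B(x_k,2\sqrt\lambda\,b)$ in the interior of $\Omega$. In the coordinates $t=H(x_k)^{1/2}(x-x_k)$, define $f_k=t_1F(\|t\|)$. Here $F$ is smooth, constant near zero, equal to $s^{-2}$ for $s\in[a,b]$, and zero for $s\ge2b$. We choose it so that $|F^{(j)}(s)|\le C(a+s)^{-2-j}$ for $j\le2$. Then

$$\|f_k\|_\infty\le Ca^{-1},\qquad\|\nabla f_k\|_{L^1}\le C\log n,\qquad\|\nabla^2f_k\|_\infty\le Ca^{-3}.$$

Put $S_k=\int f_k\circ T_0^{-1}d(Q_n-Q)$ and $L_0=\|T_n-T_0\|_{L^\infty(P)}$. Write $T_n-T_0=\nabla w$, where $w$ is $L_0$-Lipschitz.

**Step 1: If $L_0\le n^{-2/5}$, then $\max_k|S_k|\le CL_0$.** We have $S_k=\int(f_k\circ T_0^{-1}\circ T_n-f_k)\,dP$. A Taylor expansion, followed by freezing $p$ and $H$ at $x_k$, gives

$$S_k=p(x_k)\int\langle H(x_k)^{-1}\nabla f_k,\nabla w\rangle\,dx+O\big(L_0^2a^{-3}+L_0(L_0^\alpha+b^\alpha)\log n\big).$$

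The error term is $o(L_0)$. The integral equals $-\int w\,\Delta_tf_k\,dx$. Since $t_1/\|t\|^2$ is harmonic away from zero, $\Delta_tf_k$ is supported in $\{\|t\|\le a\}\cup\{b\le\|t\|\le2b\}$. On these two sets it is bounded by $Ca^{-3}$ and $Cb^{-3}$, respectively. It is odd, so it has integral zero on each. The Lipschitz bound on $w$ shows that each set contributes at most $CL_0$.

**Step 2: With probability tending to one, $\max_k|S_k|\ge c\log n/\sqrt n$.** Condition on which ball, if any, contains each point $T_0^{-1}(Y_i)$. With probability tending to one, all counts satisfy $n_k\ge cnb^2$.

Conditionally, the $S_k$ are independent. Each $nS_k$ is a constant plus a sum of $n_k$ i.i.d. variables bounded by $C/a$. We have $\int f_k^2dP\ge c\log n$ and $\int|f_k|dP\le Cb$, so these variables have variance at least $cb^{-2}\log n$. The sum therefore has standard deviation $s_k\ge c\sqrt{n\log n}$, and its Berry–Esseen error is at most $Cn^{-2/5}$.

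Whatever the conditional mean of $S_k$, it follows that $|nS_k|\ge s_k\sqrt{\log n}/4$ with probability at least $n^{-1/32-o(1)}$. There are at least $cn^{1/10}$ independent trials, so this occurs for some $k$ with probability tending to one.

The two steps give $L_0\ge\min\{n^{-2/5},\,c\log n/\sqrt n\}$, which proves the claim. ∎

## Appendix D. Proofs for the Exact Algorithm

### D.1 Proof of Theorem 8

**Step 1: Correctness on every input.** This step is the shielding argument of Schmitzer (2016). Suppose $\pi$ passes certification. Linear programming duality gives a slack function $s(x,y)=\|x-y\|^2-\phi(x)-\psi(y)$, which is nonnegative on $\mathcal G$ and zero on the support of $\pi$.

Fix a target atom $y$, and let $x$ minimize $s(\cdot,y)$. If $(x,y)\notin\mathcal G$, then $y$ lies in a cube shielded from $x$ by some $x'\in\mathcal N(x)$. Hence

$$s(x,y)=s(x',y)+s(x,t(x'))-s(x',t(x'))+2\langle x'-x,y-t(x')\rangle>s(x',y),$$

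a contradiction. Thus $(x,y)\in\mathcal G$, and $s\ge0$ on all pairs. So $\pi$ is optimal. The dense solver guarantees termination in time $n^{2+o(1)}$.

From now on, the input is regular and $n$ is large.

**Step 2: Every $\pi_j$ is optimal.** Suppose this holds for some $j\le J$. The measures at levels $j$ and $j+1$ are within $W_\infty$-distance $\eta=C2^{-j}$ of $P$ and $Q$. Let $x'$ be a child of the source atom $x$. After enlarging $C$, there is a point $x^\circ\in\Omega$ within $\eta$ of both.

Let $y'$ be a partner of $x'$ under any optimal coupling at level $j+1$. Applying Theorem 4 at both levels gives

$$\|y'-t_j(x)\|\le\|y'-T_0(x^\circ)\|+\|T_0(x^\circ)-t_j(x)\|\le C2^{-j}\log n\le\Lambda2^{-j}.$$

The sparse graph therefore contains every optimal coupling, and $\pi_{j+1}$ is optimal. By induction $\pi$ is optimal, so it passes certification.

Each source atom has at most $C\Lambda^d(\log n)^{d+1}$ neighbors in each of these graphs. They can be listed in polylogarithmic time from a sorted table of occupied dyadic cubes. The same bound applies to $\mathcal N(x)$.

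**Step 3: Few cubes survive.** Put $\tau=\Lambda h$. Fix a source atom $x$, and choose $x^\circ\in\Omega$ within $h$ of it. Let $S$ be a cube of side $s\ge h$ containing a target atom, and choose $y^\circ\in\Omega'$ within $h$ of that atom. Write $y^\circ-T_0(x^\circ)=Dv$, where $\|v\|=1$ and $D\ge0$. We claim that $S$ is shielded from $x$ if $D\ge C_1(s+\tau)$, for a large constant $C_1$.

Convexity of $\Omega'$ allows us to define

$$\bar x=T_0^{-1}\Big(T_0(x^\circ)+\frac{\tau}{2\lambda}v\Big).$$

We have $\|\bar x-x^\circ\|\le\tau/2$, and (2) gives $\langle\bar x-x^\circ,v\rangle\ge\tau/(2\lambda^2)$. Since $W_\infty(\hat P,P)\le h$, some source atom $x'$ lies within $h$ of $\bar x$. For large $n$, it satisfies $x'\in\mathcal N(x)$ and $\langle x'-x,v\rangle\ge\tau/(4\lambda^2)$.

Theorem 4 gives $\|t(x')-T_0(\bar x)\|\le Ch\log n\le\tau$. Thus $y-t(x')=Dv+O(s+\tau)$ for every $y$ in the closure of $S$, and

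$$\langle x'-x,y-t(x')\rangle\ge\frac{D\tau}{4\lambda^2}-C\tau(s+\tau)>0.$$

This proves the claim. All surviving cubes of side $s$ lie within $C(s+\tau)$ of $T_0(x^\circ)$, so there are at most $C\Lambda^d$ of them. A shielding test needs only the $2^d$ vertices of a cube and the atoms in $\mathcal N(x)$. Hence $\mathcal G$ has $n(\log n)^{O(1)}$ edges, and is built in time $n(\log n)^{O(1)}$.

Altogether, the algorithm solves $O(\log n)$ flow problems with $n(\log n)^{O(1)}$ edges. After scaling, their data are integers bounded by $n^{O(1)}$. Theorem 3 completes the proof. ∎

### D.2 Proof of Corollary 9

We have $\kappa_n=o(h)$. The expected number of rounded points in a cube of side $h$ is at most $C(\log n)^d$. By Theorem 2 and a Chernoff bound, the rounded input is regular with probability at least $1-Cn^{-2}$. Theorem 8 gives expected time $n^{1+o(1)}+Cn^{-2}n^{2+o(1)}=n^{1+o(1)}$. With unit supplies and demands, an integral flow is a matching.

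For the last assertion, we use an isolation argument in the spirit of Beier and Vöcking (2006). Let $m_{ij}$ be the least cost in (1), for the unrounded samples, among permutations with $\sigma(i)=j$. Then $m_{ij}-\|X_i-Y_j\|^2$ does not depend on $X_i$. For $j\ne k$, the difference $m_{ij}-m_{ik}$ is therefore affine in $X_i$, with gradient $2(Y_k-Y_j)$. Since the densities are bounded and $d\ge2$,

$$\mathbb P\big(|m_{ij}-m_{ik}|\le n^{-5}\big)\le Cn^{-5}\,\mathbb E\|Y_j-Y_k\|^{-1}\le Cn^{-5}.$$

The costs of the best and second-best permutations are $m_{ij}$ and $m_{ik}$ for some such triple. By a union bound, they differ by more than $n^{-5}$ with probability at least $1-Cn^{-2}$. Rounding changes the cost of each permutation by at most $Cn^{-6}$, so for large $n$ it preserves the unique minimizer. ∎
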